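\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\pP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bI}{\mathbf I}
\newcommand{\bY}{\mathbf Y}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\sK}{\mathsf K}
\newcommand{\ww}{\mathfrak w}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\mathsf{ep}}

\theoremstyle{plain}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Gallavotti--Cohen fluctuation theorem for a particle in a Navier--Stokes flow driven by a degenerate white-in-time noise}
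\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the fluctuation theorem for a particle carried by a two-dimensional stochastic Navier--Stokes flow and observed at equally spaced times. The entropy production satisfies a large deviations principle with the Gallavotti--Cohen symmetry, and the corresponding relation holds at the process level. The viscosity is arbitrary, and four forced Fourier modes suffice. We show that the law of the particle is a Gibbs measure with a H\"older potential. The main step is a gradient estimate, obtained by Malliavin calculus, for Feynman--Kac operators whose weight is a Dirac mass at the position of the particle.

\smallskip\noindent
{\bf AMS subject classification:} 35Q30, 37D35, 60F10, 60H07, 82C05, 93B05

\smallskip\noindent
{\bf Keywords:} Navier--Stokes system, Lagrangian particle, entropy production, fluctuation relation, large deviations, Malliavin calculus, Gibbs measure
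\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

We are concerned with the time asymmetry of the motion of a single particle in a randomly forced fluid. The velocity field $u$ has zero mean on the torus $\T^2=\R^2/2\pi\Z^2$ and solves the Navier--Stokes (NS) system, and the particle follows the flow:
\begin{gather}
\p_tu-\nu\Delta u+\langle u,\nabla\rangle u+\nabla p=f+\sum_{l\in\KK}b_l\dot W_l(t)e_l,\qquad \operatorname{div}u=0,\label{0.1}\\
\dot y=u(t,y),\qquad y\in\T^2.\label{0.2}
\end{gather}
Here $\nu>0$, the set $\KK\subset\Z^2\setminus\{0\}$ is finite, $b_l\ne0$, and the $W_l$ are independent Brownian motions. Of each pair of opposite wave vectors, one carries the mode $e_l=l^\perp\cos\langle l,x\rangle$ and the other the mode $e_l=l^\perp\sin\langle l,x\rangle$. The deterministic force $f$ is any element of $\operatorname{span}\{e_l:l\in\KK\}$, possibly zero. We work under the condition of Hairer and Mattingly~\cite{HM06}.
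\begin{description}
\item[(H)] {\sl We have $\KK=-\KK$, the group generated by $\KK$ is $\Z^2$, and two non-parallel elements of $\KK$ have different lengths.}
\end{description}
It holds, for instance, for $\KK=\{\pm(1,0),\pm(1,1)\}$.

Let $\mu$ be a stationary measure for \eqref{0.1}. (It is unique~\cite{HM06,GHM}, but we do not use this.) The flow of \eqref{0.2} preserves the normalised Lebesgue measure $\mathrm dy$, so $\mu\otimes\mathrm dy$ is stationary for the pair $(u,y)$. We fix $\tau>0$ and consider the stationary sequence $y_k=y(k\tau)$, $k\in\Z$. If $(y_0,\dots,y_n)$ has a positive density $\rho_n$, the {\it entropy production} in $n$ steps is
\begin{equation}\label{0.3}
\sigma_n=\log\frac{\rho_n(y_0,y_1,\dots,y_n)}{\rho_n(y_n,\dots,y_1,y_0)}.
\end{equation}
It compares the likelihood of a record of positions with that of the same record read backwards.

The fluctuation theorem asserts that $\sigma_n/n$ satisfies a large deviations principle (LDP) whose rate function has a universal symmetry. It originates in the works of Evans and Searles~\cite{ES} and Gallavotti and Cohen~\cite{GC}. It was extended to Markov processes in~\cite{LS}, to Gibbs measures in~\cite{Maes}, and to more general measures on finite-alphabet shifts in~\cite{CJPS}. For PDEs, it was proved in~\cite{JNPS15} for the Burgers equation with rough random kicks.

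The problem for a fluid particle was posed by Jak\v si\'c, Nersesyan, Pillet, and Shirikyan~\cite{JNPS21}, and theirs is the closest earlier work. They consider a bounded random force acting on all Fourier modes. They prove a process-level LDP for the pair $(u,y)$, the existence of positive densities $\rho_n$, and the boundedness of $\sigma_n/n$. The LDP for $\sigma_n/n$ and the fluctuation relation are left open. The difficulty is that $(y_k)$ is not a Markov chain: $\rho_n$ is an integral over an infinite-dimensional hidden field, so $\sigma_n$ is not a priori a sum of local terms. Other aspects of the motion \eqref{0.2} are better understood; see~\cite{BBPS,CR} for Lagrangian chaos and mixing. To our knowledge, the fluctuation theorem for the particle has not been proved for any randomly forced NS system. We prove it for the white-in-time force in \eqref{0.1}.

\begin{mtheorem}
Let Condition {\rm(H)} hold. For any $\nu>0$ and $\tau>0$, the densities $\rho_n$ exist and are positive, and $\sigma_n/n$ satisfies the LDP with a good rate function $I$ such that
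$$
I(-r)=I(r)+r,\qquad r\in\R.
$$
\end{mtheorem}

Theorem~\ref{T:1.1} contains more, including the process-level relation and a criterion for the strict positivity of the mean entropy production. That criterion requires $f\neq0$ and small $\tau$; we do not settle strict positivity in the other cases. The bounded forces of~\cite{JNPS21} are not treated here.

Our starting point is an idea of Nersesyan, Peng, and Xu~\cite{NPX}, recently applied to the Boussinesq system in~\cite{WHZ}. They estimate the gradient of a Feynman--Kac semigroup by trading a variation of the initial condition for a variation of the noise, using the control of~\cite{HM06}. The error of this trade can be made to decay at any prescribed rate, so it beats the exponential growth of the weight. We write $\rho_n$ as a product of Feynman--Kac operators whose weights are Dirac masses at $y_1,\dots,y_n$. Such a weight cannot be differentiated. We therefore correct the control so that it reproduces the variation of the particle {\it exactly}, and we estimate the remaining error conditionally on the position of the particle. It follows that the conditional law of the velocity field forgets its initial value exponentially fast, along {\it every} sequence of positions. (For typical sequences of noisy observations, and sufficiently many forced modes, forgetting without a rate is proved in~\cite{TvH}.) This gives the Gibbs property, from which the fluctuation theorem follows as in~\cite{Maes}.

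Section~\ref{S:1} states the results and reduces them to four properties of the conditioned operators. Section~\ref{S:2} develops the Malliavin calculus that we need. Three of the properties are proved in Section~\ref{S:3}, and the fourth in Section~\ref{S:4}.

\subsubsection*{Notation}

Integrals over $\T^2$ are taken with respect to the normalised Lebesgue measure.

\smallskip\noindent
$H^s$ is the Sobolev space of real functions on $\T^2$ with zero mean, $\|\cdot\|_s$ is its homogeneous norm, and $\|\cdot\|=\|\cdot\|_0$. We write $D_R$ for the closed ball of radius $R$ in $H^4$ centred at zero. It is compact in $H^3$.

\smallskip\noindent
The state of the fluid is its vorticity $w=\nabla\wedge u$, and $u=\sK w$ is the Biot--Savart law. We regard $\mu$ as a law of $w$.

\smallskip\noindent
$\bY=(\T^2)^\Z$ carries the metric $\sum_k2^{-|k|}|y_k-y_k'|$, and $\bP$ is the law of $(y_k)$. The shift is $(Ty)_k=y_{k+1}$, and $S_n\psi=\sum_{k=1}^n\psi\circ T^k$. The time reversal is $\hat y_k=y_{-k}$; its action on functions and measures is also denoted by a hat. A {\it function of the past} is one that depends only on $(y_k)_{k\le0}$.

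\smallskip\noindent
For a measure $\pi$, we write $\pi(F)=\int F\dd\pi$. Positive constants $C,c$ may depend on $\tau$ and on the coefficients of \eqref{0.1}.

\section{Main results}\label{S:1}

\subsection{Fluctuation relations and loss of memory}

\begin{theorem}\label{T:1.1}
Under Condition {\rm(H)}, the following assertions hold for any $\nu,\tau>0$.
\begin{description}
\item[Gibbs property.] There are H\"older functions of the past $\varphi$ and $j$ such that
\begin{equation}\label{1.1}
|\log\rho_n(y_0,\dots,y_n)-S_n\varphi(y)|+|\sigma_n(y)-S_nj(y)|\le C
\end{equation}
for all $y\in\bY$ and $n\ge1$.
\item[Level-1 relation.] The limit $e(\alpha)=\lim_n n^{-1}\log\E e^{-\alpha\sigma_n}$ exists and is real-analytic on $\R$, and $e(\alpha)=e(1-\alpha)$. The sequence $\sigma_n/n$ satisfies the LDP with the good rate function $I(r)=\sup_\alpha(-\alpha r-e(\alpha))$, and $I(-r)=I(r)+r$.
\item[Level-3 relation.] The empirical measures $n^{-1}\sum_{k=1}^n\delta_{T^ky}$ satisfy the LDP in the weak topology with a good rate function $\bI$. For every shift-invariant probability measure $\lambda$ on $\bY$,
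$$
\bI(\hat\lambda)=\bI(\lambda)+\lambda(j).
$$
\item[Mean entropy production.] Almost surely, $\sigma_n/n\to\ep:=\bP(j)\ge0$, and $\ep=0$ if and only if $\hat\bP=\bP$. If
\begin{equation}\label{1.2}
2\nu\|f\|^2>\mathfrak B\,\|\nabla f\|_{L^\infty},\qquad \mathfrak B=\sum_{l\in\KK}b_l^2\|e_l\|^2,
\end{equation}
then $\ep>0$ for all sufficiently small $\tau$.
\end{description}
\end{theorem}

For any viscosity, \eqref{1.2} holds for all sufficiently large multiples of a given force $f\ne0$. Theorem~\ref{T:1.1} is deduced from a statement about the conditional densities
$$
g_n(y_0,\dots,y_n)=\frac{\rho_n(y_0,\dots,y_n)}{\rho_{n-1}(y_0,\dots,y_{n-1})},\qquad g_0=\rho_0=1.
$$

\begin{theorem}\label{T:1.2}
Under Condition {\rm(H)}, there are $C>1$ and $q\in(0,1)$ with the following properties. For each $n\ge1$, the density $\rho_n$ exists and is Lipschitz with constant $C^n$. Moreover, at every point, $C^{-1}\le g_n\le C$ and
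\begin{equation}\label{1.3}
|\log g_n(y_0,y_1,\dots,y_n)-\log g_{n-1}(y_1,\dots,y_n)|\le Cq^n.
\end{equation}
\end{theorem}

\subsection{Proof of Theorem~\ref{T:1.1}}

{\it Step 1: Gibbs property.} Set
\begin{align*}
\varphi_n(y)&=\log g_n(y_{-n},\dots,y_0),\\
\varphi_n^*(y)&=\log\rho_n(y_0,y_{-1},\dots,y_{-n})-\log\rho_{n-1}(y_{-1},\dots,y_{-n}),
\end{align*}
and $\varphi_0=\varphi_0^*=0$. We have
$$
\varphi_n^*-\varphi_{n-1}^*=\log g_n(y_0,y_{-1},\dots,y_{-n})-\log g_{n-1}(y_{-1},\dots,y_{-n}).
$$
By \eqref{1.3}, both sequences converge uniformly at the rate $q^n$, to limits $\varphi$ and $\varphi^*$. Their $n$-th terms are Lipschitz on $\bY$ with constant $C^n$, so the limits are H\"older. The identities
$$
\log\rho_n=\sum_{k=1}^n\varphi_k\circ T^k,\qquad \sigma_n=\sum_{k=1}^n(\varphi_k-\varphi_k^*)\circ T^k
$$
give \eqref{1.1} with $j=\varphi-\varphi^*$.

\smallskip
{\it Step 2: Pressure.} For a H\"older function of the past $\psi$, define the Ruelle operator
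$$
\mathcal R_\psi F(y)=\int_{\T^2}e^{\psi(y,z)}F(y,z)\dd z,
$$
where $(y,z)$ is the past obtained by appending $z$ to $y$. We use the Ruelle--Perron--Frobenius theorem for compact alphabets~\cite{LMMS,CS}: on the space of H\"older functions, $\mathcal R_\psi$ has a simple positive eigenvalue with a strictly positive eigenfunction, and the rest of its spectrum lies in a disc of smaller radius.

By martingale convergence, $e^{\varphi}$ is the conditional density of $y_0$ given $(y_k)_{k<0}$. Hence $\E e^{S_n\psi}=\E\,\mathcal R_{\varphi+\psi}^n1$, and
$$
\Lambda(\psi)=\lim_{n\to\infty}\frac1n\log\E e^{S_n\psi}
$$
is the logarithm of the leading eigenvalue of $\mathcal R_{\varphi+\psi}$. By perturbation theory, $\Lambda$ is real-analytic on finite-dimensional spaces of such functions $\psi$. Shifting $\psi$ changes $S_n\psi$ by $O(1)$, so the same is true for Lipschitz functions of finitely many coordinates. These are dense in $C(\bY)$, so the limit $\Lambda(\psi)$ exists for all continuous $\psi$.

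\smallskip
{\it Step 3: Fluctuation relations.} By \eqref{1.1}, $e(\alpha)=\Lambda(-\alpha j)$. Reversing the order of the integration variables shows that $\E e^{-\alpha\sigma_n}=\E e^{-(1-\alpha)\sigma_n}$. The G\"artner--Ellis theorem gives the level-1 LDP, and the symmetry of $I$ follows from that of $e$.

Since $\bY$ is compact and $\Lambda$ is differentiable on a dense subspace, the level-3 LDP holds with
$$
\bI(\lambda)=\sup_{\psi\in C(\bY)}\big(\lambda(\psi)-\Lambda(\psi)\big);
$$
see~\cite{Kifer} or Section~4.6 of~\cite{DZ}. If $\psi$ depends on finitely many coordinates, the same reversal shows that $\log\E e^{S_n\hat\psi}=\log\E e^{S_n\psi-\sigma_n}+O(1)$. Thus $\Lambda(\hat\psi)=\Lambda(\psi-j)$, and this extends to all continuous $\psi$. Therefore
$$
\bI(\hat\lambda)=\sup_\psi\big(\lambda(\psi)-\Lambda(\hat\psi)\big)=\sup_\psi\big(\lambda(\psi)-\Lambda(\psi-j)\big)=\bI(\lambda)+\lambda(j).
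$$

{\it Step 4: Mean entropy production.} By convexity and stationarity, the derivative of $\Lambda$ at zero in any of the above directions $\psi$ is $\bP(\psi)$. Hence $\bP$ is the only zero of $\bI$, and $\ep$ is the only zero of $I$. The Borel--Cantelli lemma gives $\sigma_n/n\to\ep$. The level-3 relation gives $\ep=\bI(\hat\bP)$, which vanishes exactly when $\hat\bP=\bP$.

Assume \eqref{1.2}, and let $\bar u=\E u$ be the mean flow. Suppose that $\bar u=0$. The stationary energy balance $\nu\E\|\nabla u\|^2=\langle f,\bar u\rangle+\mathfrak B/2$ then gives $\E\|u\|^2\le\mathfrak B/(2\nu)$. Averaging \eqref{0.1} and testing it against $f$, we get $\|f\|^2\le\|\nabla f\|_{L^\infty}\E\|u\|^2$, which contradicts \eqref{1.2}. Thus $\bar u\ne0$, and there are smooth functions $a,b$ on $\T^2$ with $\int a\,\bar u\cdot\nabla b\ne0$. By \eqref{0.2} and incompressibility,
$$
\E\big[a(y_0)b(y_1)-b(y_0)a(y_1)\big]=2\tau\int_{\T^2}a\,\bar u\cdot\nabla b+o(\tau)\quad\text{as }\tau\to0.
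$$
So $\hat\bP\ne\bP$ for small $\tau$. \qed

\subsection{Proof of Theorem~\ref{T:1.2}}\label{S:1.3}

On $H^4$ we introduce the weights
$$
\ww(w)=(1+\|w\|_4)^N+e^{\eta\|w\|^2},\qquad \ww^+(w)=(1+\|w\|_4)\,\ww(w),
$$
where $\eta>0$ and $N\ge1$ are chosen in Sections~\ref{S:2} and~\ref{S:3}. Note that $\ww$ is convex. Let $\BB$ be the space of functions $F:H^4\to\R$ satisfying, for some $C$,
$$
|F(w)|\le C\ww(w),\qquad |F(w)-F(w')|\le C\|w-w'\|_3\max\{\ww(w),\ww(w')\}.
$$
The least such $C$ is $\|F\|_\BB$. We also use the weaker norm $\|F\|_+=\sup|F|/\ww^+$.

In Section~\ref{S:3} we construct non-negative kernels $L_{y,y'}$ on $H^4$ such that the solution issued from $(w,y)$ satisfies
\begin{equation}\label{1.4}
\E_{w,y}\big[F(w_\tau)\chi(y(\tau))\big]=\int_{\T^2}\chi(y')L_{y,y'}F(w)\dd y'.
\end{equation}
Formally, $L_{y,y'}F(w)=\E_{w,y}[F(w_\tau)\delta_{y'}(y(\tau))]$. These kernels have four properties, with constants independent of $y$ and $y'$.
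\begin{description}
\item[Growth property.] $L_{y,y'}\ww^+(w)\le C\ww(w)/(1+\|w\|_4)$.
\item[Lipschitz continuity.] For $F\in\BB$, the function $(y,y')\mapsto L_{y,y'}F(w)$ is Lipschitz with constant $C\|F\|_\BB\ww(w)$.
\item[Gradient estimate.] For every $\e>0$ there is $C_\e$ such that
\begin{equation}\label{1.5}
\|L_{y,y'}F\|_\BB\le\e\|F\|_\BB+C_\e\|F\|_+,\qquad F\in\BB.
\end{equation}
\item[Uniform irreducibility.] For every $R>0$ and every closed ball $O\subset H^4$ of positive radius, there is $p(R,O)>0$ such that $L_{y,y'}(w,O)\ge p(R,O)$ for $w\in D_R$.
\end{description}
Let us derive the theorem from them. The argument combines an inequality of Doeblin--Fortet type with a minorisation. It is a non-autonomous and quantitative counterpart of the criterion for generalised Markov semigroups in~\cite{JNPS18}.

\smallskip
{\it Step 1: Conditional measures.} Let $L$ be any of the kernels, and put $p_R=p(R,D_1)$. By the growth property, $L\ww\le\frac12p_1\ww+C_1\mathbf 1_{D_R}$ for some $R$ and $C_1$. Let $\PP$ be the set of probability measures with $\pi(\ww)\le M\pi(D_1)$, where $M\ge2C_1/p_R$. For $\pi\in\PP$,
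$$
\pi L(\ww)\le\tfrac12Mp_1\pi(D_1)+C_1\pi(D_R)\le M\,\pi L(D_1).
$$
So $\PP$ is invariant under $\pi\mapsto\pi L/\pi L(1)$. We have $\mu(\ww)<\infty$ by \eqref{2.2} and \eqref{2.3} below, and $\mu(D_1)>0$ by stationarity and irreducibility. Hence we may assume that $\mu\in\PP$.

Take any sequence $L_1,L_2,\dots$ of the kernels and any $\pi_0\in\PP$. Set
$$
\lambda_k=\pi_{k-1}L_k(1),\qquad \bar L_k=L_k/\lambda_k,\qquad \pi_k=\pi_{k-1}\bar L_k.
$$
Since $\pi(\ww)\le M$ and $\pi(D_1)\ge1/M$ on $\PP$, growth and irreducibility give
\begin{equation}\label{1.6}
C^{-1}\le\lambda_k\le C,\qquad\pi_k(\ww^+)\le C,\qquad\pi_k(O)\ge c(O),\qquad k\ge1,
\end{equation}
for every ball $O$. All constants below are independent of $\pi_0$ and of the sequence.

\smallskip
{\it Step 2: A Doeblin--Fortet inequality.} By compactness, for any $R,r>0$ there is a finite family $\mathcal O(R,r)$ of $H^4$-balls in $D_{R+1}$ with the following property: each point of $D_R$ is within $H^3$-distance $r$ of all the points of one of them. Averaging over that ball with respect to $\pi_k$, we get
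$$
\|F\|_+\le(R^{-1}+C_Rr)\|F\|_\BB+C_{R,r}\,\pi_k(|F|).
$$
Together with \eqref{1.5} and \eqref{1.6}, this gives a constant $C_0$ such that
\begin{equation}\label{1.7}
\|\bar L_kF\|_\BB\le\tfrac14\|F\|_\BB+C_0\,\pi_k(|F|),\qquad k\ge1.
\end{equation}

{\it Step 3: Minorisation.} We claim that for each $A>0$ there is $c_A>0$ such that
\begin{equation}\label{1.8}
F\ge0,\quad\|F\|_\BB\le A,\quad\pi_k(F)\ge\tfrac12\quad\Longrightarrow\quad\bar L_kF\ge c_A\text{ on }D_1.
\end{equation}
Indeed, $\pi_k(F\mathbf 1_{D_R^c})\le CA/R\le1/4$ for large $R$, so $F\ge1/4$ at some point of $D_R$. For small $r$, it follows that $F\ge1/8$ on a ball of $\mathcal O(R,r)$. Irreducibility now gives \eqref{1.8}.

\smallskip
{\it Step 4: Contraction.} Let $\pi_k(F)=0$, so that $\pi_{k-1}(\bar L_kF)=0$. Put
$$
a=\pi_k(|F|),\quad b=\|F\|_\BB,\quad a'=\pi_{k-1}(|\bar L_kF|),\quad b'=\|\bar L_kF\|_\BB.
$$
We always have $a'\le a$. If $b>4C_0a$, then $b'\le b/2$ by \eqref{1.7}. If $b\le4C_0a$, we apply \eqref{1.8} to $F^+/a$ and $F^-/a$ and obtain
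$$
a'=a-2\pi_{k-1}\big(\min\{\bar L_kF^+,\bar L_kF^-\}\big)\le(1-\delta)a
$$
with a fixed $\delta>0$. Let $\gamma=\delta/(2C_0)$. In both cases $a'+\gamma b'\le q(a+\gamma b)$ with a fixed $q<1$. Iterating, we find that
\begin{equation}\label{1.9}
\|\bar L_1\cdots\bar L_n(F-\pi_n(F))\|_\BB\le Cq^n\|F\|_\BB,\qquad F\in\BB.
\end{equation}

Let $\pi_n'$ be defined by the same kernels, starting from another measure $\pi_0'\in\PP$. Then
$$
\pi_n'(F)-\pi_n(F)=\frac{\pi_0'\big(\bar L_1\cdots\bar L_n(F-\pi_n(F))\big)}{\pi_0'(\bar L_1\cdots\bar L_n1)}.
$$
The positive functions $F_k=\bar L_{k+1}\cdots\bar L_n1$ satisfy $\pi_k(F_k)=1$, so they are bounded in $\BB$ by \eqref{1.7}. Applying \eqref{1.8} to $F_1$, we see that the denominator is bounded below. Thus \eqref{1.9} gives
\begin{equation}\label{1.10}
|\pi_n'(F)-\pi_n(F)|\le Cq^n\|F\|_\BB.
\end{equation}

{\it Step 5: Densities.} Take $L_k=L_{y_{k-1},y_k}$ and $\pi_0=\mu$. By \eqref{1.4} and the Markov property, $\rho_n=\mu(L_1\cdots L_n1)$. Hence
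$$
g_n=\lambda_n=\pi_{n-1}(L_n1),
$$
and \eqref{1.6} gives the bounds on $g_n$. The number $g_{n-1}(y_1,\dots,y_n)$ is obtained in the same way from $L_2,\dots,L_n$, starting from $\mu$ in place of $\pi_1$. So \eqref{1.10} implies \eqref{1.3}. Finally, the kernels are bounded on $\BB$ and satisfy $L\ww\le C\ww$. Changing one factor at a time in $\mu(L_1\cdots L_n1)$, we obtain the Lipschitz bound. \qed

\section{Elements of Malliavin calculus}\label{S:2}

Let $d=|\KK|$, let $\{\theta_l\}$ be the standard basis of $\R^d$, and set $\phi_l=\nabla\wedge e_l$ and $Q\theta_l=b_l\phi_l$. Then $\nabla\wedge f=Q\bar f$ for some $\bar f\in\R^d$. The Wiener space $\Omega=C_0([0,\tau];\R^d)$ is endowed with the supremum norm $|\xi|$. For each $\xi\in\Omega$, we solve
\begin{equation}\label{2.1}
\p_tw_t=\nu\Delta w_t-B(w_t,w_t)+Q(\bar f+\dot\xi),\qquad \dot y(t)=(\sK w_t)(y(t)),
\end{equation}
with initial condition $(w,y)$. Here $B(a,b)=\langle\sK a,\nabla\rangle b$, and we write $\tilde B(a,b)=B(a,b)+B(b,a)$. Put
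$$
X=w_\tau,\qquad Y=y(\tau),\qquad Z=1+|\xi|^2+\sup_{t\le\tau}\|w_t\|^2+\int_0^\tau\|w_t\|_1^2\dd t.
$$
We use two known facts. First, there are $\eta_0>0$, $\vartheta_0\in(0,1)$, and $C$ such that
\begin{equation}\label{2.2}
\E e^{\kappa\|X\|^2}\le Ce^{\vartheta_0\kappa\|w\|^2},\quad \E e^{\kappa Z}\le Ce^{C\kappa\|w\|^2},\quad \mu\big(e^{\kappa\|\cdot\|^2}\big)<\infty
\end{equation}
for $0<\kappa\le\eta_0$; see Lemma~4.10 in~\cite{HM06}, the appendix of~\cite{HM08}, and Chapter~2 of~\cite{KS}. We fix $\eta=\eta_0/4$. Second, Condition (H) implies the following property; see Section~3 of~\cite{MP}.
\begin{description}
\item[Saturation.] {\sl A linear space of trigonometric polynomials that contains $\phi_l$ and is invariant under $\tilde B(\phi_l,\cdot)$, for all $l\in\KK$, contains every trigonometric polynomial with zero mean.}
\end{description}

We call a function of $(w,y,\xi)\in H^3\times\T^2\times\Omega$ {\it tame} if its norm is bounded by
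$$
C(1+\|w\|_3)^n\exp(CZ^{3/4})
$$
for some $C$ and $n$. The number $n$ is its {\it degree}. Sums and products of tame functions are tame. The letter $\Gamma$ denotes a tame bound, which may change from line to line.

\begin{lemma}\label{L:2.1}
For every $s\ge0$ there are $C_s$ and $n_s$ such that
\begin{equation}\label{2.3}
\|w_t\|_s\le C_s(Z/t)^{n_s},\qquad 0<t\le\tau.
\end{equation}
The solution of \eqref{2.1} is a $C^2$ function of $(w,y,\xi)\in H^3\times\T^2\times\Omega$ with values in $C([0,\tau];H^3\times\T^2)$, and $X$ is $C^2$ with values in $H^4$. The quantity $\sup_t\|w_t\|_3$ and the first two derivatives of the solution are tame.
\end{lemma}

\begin{proof}
For $s\ge0$ we have $\|B(a,b)\|_{s-5/4}\le C\|a\|_s\|b\|_s$. The heat semigroup maps $H^{s-5/4}$ to $H^{s+1/2}$ with norm $O(t^{-7/8})$. So each use of Duhamel's formula gains half a derivative at a polynomial cost. Starting from $\sup_t\|w_t\|\le Z^{1/2}$, we obtain \eqref{2.3} and $\sup_t\|w_t\|_3\le C(Z+\|w\|_3)^n$. The implicit function theorem, applied to the same formula, gives smooth dependence of $w_t$ on $(w,\xi)$.

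Consider the linearised equation $\p_t\zeta=\nu\Delta\zeta-\tilde B(w_t,\zeta)$. Since
$$
|\langle\tilde B(w_t,\zeta),\zeta\rangle|\le C\|w_t\|_1\|\zeta\|^{3/2}\|\zeta\|_1^{1/2},
$$
its propagator is bounded in $L^2$ by $\exp(C\int\|w_t\|_1^{4/3})\le\exp(CZ^{2/3})$. The variation of $w_t$ in a direction $h\in\Omega$ is $Qh$ plus a solution of this equation with the source $\nu\Delta Qh-\tilde B(w_t,Qh)$. The second variations solve it with the source $-\tilde B(\zeta_1,\zeta_2)$, where $\zeta_1,\zeta_2$ are first variations. The above bootstrap turns the $L^2$ bounds into tame bounds in $H^3$.

The velocity and its variations are therefore tame in $C([0,\tau];C^2(\T^2))$. By Gronwall's inequality, the first two variations of $y(t)$ are bounded by $\Gamma\exp(C\int\|\nabla u\|_{L^\infty})$. Take $\e\in(0,1)$ with $\e n_2\le1/4$. Then
$$
\|\nabla u(t)\|_{L^\infty}\le C\|w_t\|_1^{1-\e}\|w_t\|_2^\e\le C(1+\|w_t\|_1)(Z/t)^{1/4}.
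$$
Hence $\int_0^\tau\|\nabla u\|_{L^\infty}\dd t\le CZ^{3/4}$.
\end{proof}

We differentiate along a countable family of directions. For $i=(m,k,l)$ with $m\ge0$, $0\le k<2^m$, and $l\in\KK$, let
$$
h_i(t)=q_i\,(t-k2^{-m}\tau)^+\theta_l,\qquad q_i=4^{-m}.
$$
Then $\sum q_i<\infty$, and the $h_i$ span a dense subspace of $\Omega$. Denote by $\p_i$ the derivative in the direction $h_i$, and put $\p_c=\sum c_i\p_i$ for $c\in\ell^2$. If $c:\Omega\to\ell^2$ is of class $C^1$, its divergence is
$$
\delta(c)=\sum_i\Big(c_i\int_0^\tau\dot h_i\cdot\mathrm d\xi-\p_ic_i\Big),\qquad|\delta(c)|\le C\big(|\xi|\,\|c\|+\|\p_\xi c\|\big).
$$
In particular, $\delta(c)$ is tame if $c$ and $\p_\xi c$ are tame. For such $c$, one-dimensional Gaussian integration by parts along each $h_i$ gives
\begin{equation}\label{2.4}
\E\,\p_c\Phi=\E\,[\Phi\,\delta(c)].
\end{equation}
This holds if $\Phi$ is locally Lipschitz on the lines $\xi+\R h_i$ and the products of $|\Phi|+\sup_i|\p_i\Phi|/q_i$ with tame functions are integrable. In all our applications, the integrability follows from \eqref{2.2} and \eqref{2.3}.

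Define $A=(A_X,A_Y):\ell^2\to H^3\times\R^2$ by $Ac=\p_c(X,Y)$, and let $\MM=AA^*$. The next lemma shows that the particle component can be controlled exactly, for every noise path.

\begin{lemma}\label{L:2.2}
The operator $A_Y$ is onto. Its right inverse $S=A_Y^*(A_YA_Y^*)^{-1}$ and the derivative $\p_\xi S$ are tame.
\end{lemma}

\begin{proof}
Let $s=2^{-m}\tau$ and $h(t)=(t-\tau+s)^+\theta_l$. The corresponding variation $\zeta_t$ of $w_t$ vanishes for $t\le\tau-s$, and $\|\zeta_t\|_3\le\Gamma s$. The linearised equation then gives $\|\zeta_t-Qh(t)\|_1\le\Gamma s^2$. The variation $z$ of the particle solves $\dot z=\nabla u\,z+(\sK\zeta_t)(y(t))$, and $|y(t)-Y|\le\Gamma s$ on $[\tau-s,\tau]$. Hence
$$
\big|z(\tau)-\tfrac12s^2b_le_l(Y)\big|\le\Gamma s^3.
$$
Both the sine and the cosine modes are present for two non-parallel wave vectors. Therefore $\sum_l(b_le_l(x)\cdot v)^2\ge c|v|^2$ for all $x\in\T^2$ and $v\in\R^2$. We choose $m$ so that $s$ is comparable to a small multiple of $1/\Gamma$. As $4^{-m}h$ is one of the $h_i$, we get $A_YA_Y^*\ge cs^8$. Thus $(A_YA_Y^*)^{-1}$ is tame, and Lemma~\ref{L:2.1} completes the proof.
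\end{proof}

Let $\QQ\subset\Omega$ be the set of paths whose quadratic covariation on every dyadic subinterval $J$, along the dyadic partitions, is $|J|$ times the identity. It has full measure and is invariant under Cameron--Martin translations. The proof of the following lemma adapts the argument of Mattingly and Pardoux~\cite{MP} to the pair $(X,Y)$.

\begin{lemma}\label{L:2.3}
For all $(w,y)\in H^3\times\T^2$ and $\xi\in\QQ$, the operator $A$ has dense range.
\end{lemma}

\begin{proof}
Let $(p_\tau,r_\tau)\in H^{-3}\times\R^2$ annihilate the range. Denote by $(p_t,r_t)$ its image under the adjoint of the linearised flow from time $t$ to time $\tau$. Since the $h_i$ span a dense subspace, $\langle p_t,\phi_l\rangle\equiv0$ for $l\in\KK$. For smooth $\phi$ and $0<t<\tau$,
\begin{equation}\label{2.5}
\frac{\mathrm d}{\mathrm dt}\langle p_t,\phi\rangle=-\langle p_t,\nu\Delta\phi-\tilde B(w_t,\phi)\rangle-r_t\cdot(\sK\phi)(y(t)).
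\end{equation}
On $(0,\tau)$, the functions $r_t$ and $y(t)$ are locally Lipschitz. So are $p_t$ in $H^{-5}$ and $w_t-Q\xi_t$ in every $H^s$.

Suppose that $\langle p_t,\phi\rangle\equiv0$ for a trigonometric polynomial $\phi$. Then \eqref{2.5} takes the form
$$
\alpha_0(t)+\sum_{l\in\KK}\alpha_l(t)\,\xi_t^l=0,\qquad\alpha_l(t)=b_l\langle p_t,\tilde B(\phi_l,\phi)\rangle,
$$
with locally Lipschitz coefficients. The quadratic variation of the left-hand side is $\int\sum_l\alpha_l^2\dd t$, so $\alpha_l\equiv0$ for $l\in\KK$. By saturation, $p_t\equiv0$. Now \eqref{2.5} gives $r_t\equiv0$, and we let $t\to\tau$.
\end{proof}

Finally, we need moment bounds conditionally on $Y$. Let $\mathbb B$ be the closed unit ball of the Cameron--Martin space; it is compact in $\Omega$. By a {\it test density} we mean a smooth function $\chi\ge0$ on $\T^2$ with $\int\chi=1$. The Sobolev embedding argument below is a standard way of bounding densities; cf.~\cite{BC}.

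\begin{lemma}\label{L:2.4}
There are $\kappa>0$, $\vartheta\in(0,1)$, $n$, and $C$ such that
$$
\E\Big[e^{\eta\|X\|^2+\kappa Z}\,\mathbf 1_{\{\xi\notin\CC+\mathbb B\}}\,\chi(Y)\Big]\le C(1+\|w\|_3)^ne^{\vartheta\eta\|w\|^2}\,\pP(\Omega\setminus\CC)^{1/2}
$$
for all $(w,y)$, all test densities $\chi$, and all compact sets $\CC\subset\Omega$, including $\CC=\varnothing$.
\end{lemma}

\begin{proof}
Let $G_0$ be the minimum of $1$ and the Cameron--Martin distance from $\xi$ to $\CC$. It vanishes on $\CC$, equals $1$ outside $\CC+\mathbb B$, and satisfies $|\p_iG_0|\le Cq_i\mathbf 1_{\Omega\setminus\CC}$ almost surely. Put
$$
G=G_0\exp\big(\tfrac13(\eta\|X\|^2+\kappa Z)\big).
$$
By Lemma~\ref{L:2.1}, the functions $\|X\|^2$ and $Z$ are locally Lipschitz in $\xi$ with tame constants. Consequently,
\begin{equation}\label{2.6}
G^3+\sup_i|\p_iG/q_i|^3\le\Gamma e^{\eta\|X\|^2+\kappa Z}\,\mathbf 1_{\Omega\setminus\CC}.
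\end{equation}

Let $m$ be the image of the measure $G^3\pP$ under $Y$. For a unit vector $v\in\R^2$, take $c=Sv$, so that $\p_cY=v$. By \eqref{2.4}, for any $\psi\in C^1(\T^2)$,
$$
\E\big[G^3\,v\cdot\nabla\psi(Y)\big]=\E\big[\psi(Y)\big(G^3\delta(c)-3G^2\p_cG\big)\big].
$$
Thus $v\cdot\nabla m=b_vm$ in the sense of distributions, and Jensen's inequality gives
$$
\int|b_v|^3\dd m\le C\,\E\big[G^3|\delta(c)|^3+|\p_cG|^3\big].
$$
It follows that $m$ has a density in $W^{1,1}(\T^2)$ whose cube root belongs to $W^{1,3}(\T^2)\subset L^\infty$. By \eqref{2.6} and Lemma~\ref{L:2.2},
$$
\|m\|_{L^\infty}\le C\,\E\big[\Gamma e^{\eta\|X\|^2+\kappa Z}\mathbf 1_{\Omega\setminus\CC}\big]\le C(1+\|w\|_3)^n\,\E\big[e^{\eta\|X\|^2}e^{2\kappa Z}\mathbf 1_{\Omega\setminus\CC}\big].
$$
We apply H\"older's inequality with exponents $4,4,2$ and use \eqref{2.2}. For $\vartheta\in(\vartheta_0,1)$ and sufficiently small $\kappa$, this gives the result.
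\end{proof}

\section{Proof of the gradient estimate}\label{S:3}

\subsection{Reduction to smooth weights}

We replace the Dirac mass by a test density and prove bounds that do not depend on it. A function on $H^3$ is {\it cylindrical} if it is a smooth function of finitely many Fourier coefficients.

\begin{proposition}\label{P:3.1}
If $N$ is large enough, the following estimates hold for all $(w,y)\in H^4\times\T^2$, all test densities $\chi$, and all cylindrical $F\in\BB$:
\begin{align}
\E\big[\ww^+(X)\chi(Y)\big]&\le C\ww(w)/(1+\|w\|_4),\label{3.1}\\
\big|\E\big[F(X)\nabla\chi(Y)\big]\big|&\le C\ww(w)\|F\|_\BB,\label{3.2}\\
\big|\nabla_a\E\big[F(X)\chi(Y)\big]\big|&\le\ww(w)\big(\e\|F\|_\BB+C_\e\|F\|_+\big).\label{3.3}
\end{align}
Here $\e>0$ is arbitrary, and $\nabla_a$ is the derivative with respect to $(w,y)$ along a unit vector $a\in H^3\times\R^2$. The constants do not depend on $\chi$.
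\end{proposition}

Let us construct the kernels and deduce their first three properties. Any $F\in\BB$ is the limit, in the norm $\|\cdot\|_+$, of cylindrical functions $F_n$ with $\|F_n\|_\BB\le C\|F\|_\BB$. Indeed, let $P_n$ be the projection onto the modes $|l|\le n$, and let $\varrho_n$ be a smooth probability density on its range, supported in $D_1$. We can take
$$
F_n(w)=\int F\big((1-n^{-1})P_nw+n^{-1}\zeta\big)\varrho_n(\zeta)\dd\zeta.
$$
The two claims follow from the convexity of $\ww$ and the inequality $\|w-P_nw\|_3\le n^{-1}\|w\|_4$. By \eqref{3.1}, estimate \eqref{3.2} and the integrated form of \eqref{3.3} extend to all $F\in\BB$, up to a constant factor.

By \eqref{3.2}, the measure $\E[F(X);Y\in\mathrm dy']$ has a Lipschitz density. We define $L_{y,y'}F(w)$ as its value at $y'$. This is a positive linear functional on the vector lattice $\BB$, and by \eqref{3.1} it is continuous for $\|\cdot\|_+$. If $F_n\in\BB$ decrease to zero, then $\|F_n\|_+\to0$ by Dini's theorem on the sets $D_R$. Hence, by Daniell's theorem, the functional is a measure on $H^4$. It is weakly continuous in $y'$ as a measure on $H^3$, and \eqref{1.4} holds.

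Now let $\chi\to\delta_{y'}$. Since $\ww^+$ is lower semicontinuous on $H^3$, estimate \eqref{3.1} gives the growth property. Integrating \eqref{3.3} along segments and using the convexity of $\ww$, we obtain \eqref{1.5} and the Lipschitz continuity in $y$. The Lipschitz continuity in $y'$ is \eqref{3.2}.

\subsection{Proof of Proposition~\ref{P:3.1}}

{\it Step 1: Conditional moments.} By \eqref{2.3}, $\ww^+(X)\le Ce^{\eta\|X\|^2}Z^{n'}$ for some $n'=n'(N)$. So Lemma~\ref{L:2.4} with $\CC=\varnothing$ shows that, for a tame function $\Phi$ of degree $k$,
$$
\E\big[\ww^+(X)|\Phi|\chi(Y)\big]\le C_\Phi(1+\|w\|_3)^{n+k}e^{\vartheta\eta\|w\|^2}.
$$
The degrees of the tame functions used below are bounded by a number $k_0$ that depends neither on $N$ nor on the parameter $\beta$ of Step~2. Take $N\ge(n+k_0+1)/(1-\vartheta)$. By Young's inequality,
\begin{equation}\label{3.4}
\E\big[\ww^+(X)|\Phi|\chi(Y)\big]\le C_\Phi\,\ww(w)/(1+\|w\|_4).
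\end{equation}
For $\Phi=1$, this is \eqref{3.1}. Next, for $v\in\R^2$, formula \eqref{2.4} with $c=Sv$ gives
$$
\E\big[F(X)\,v\cdot\nabla\chi(Y)\big]=\E\big[\big(F(X)\delta(Sv)-\nabla F(X)A_XSv\big)\chi(Y)\big].
$$
The norm of $\nabla F(X)$ as a functional on $H^3$ is at most $\|F\|_\BB\ww(X)$. Hence \eqref{3.2} follows from \eqref{3.4}.

\smallskip
{\it Step 2: Choice of the control.} Let $J$ be the derivative of $(X,Y)$ with respect to $(w,y)$. By Lemma~\ref{L:2.1}, it is a compact operator on $H^3\times\R^2$. For $\beta>0$, we begin with the regularised control used in~\cite{HM06,NPX}:
$$
c^\beta=A^*(\MM+\beta)^{-1}Ja.
$$
Its error is
$$
(r_X,r_Y):=Ja-Ac^\beta=\beta(\MM+\beta)^{-1}Ja.
$$
We remove the particle component of the error by setting $c=c^\beta+Sr_Y$. Then
$$
Ja-Ac=(r,0),\qquad r=r_X-A_XSr_Y.
$$
Because the second component is zero, no derivative of $\chi$ remains after integration by parts. Formula \eqref{2.4}, applied to $F(X)\chi(Y)$, gives
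\begin{equation}\label{3.5}
\nabla_a\E\big[F(X)\chi(Y)\big]=\E\big[F(X)\delta(c)\chi(Y)\big]+\E\big[\nabla F(X)r\,\chi(Y)\big].
\end{equation}
By Lemmas~\ref{L:2.1} and~\ref{L:2.2} and the bound $\|(\MM+\beta)^{-1}\|\le\beta^{-1}$, the function $\delta(c)$ is tame, with a constant depending on $\beta$. So \eqref{3.4} bounds the first term on the right of \eqref{3.5} by $C_\beta\ww(w)\|F\|_+$. It remains to choose $\beta$ so that
\begin{equation}\label{3.6}
\E\big[\ww(X)\|r\|_3\,\chi(Y)\big]\le\e\,\ww(w).
\end{equation}

{\it Step 3: Estimate of the error.} Put $\omega_\beta=\|\beta(\MM+\beta)^{-1}J\|$. We have $\|r\|_3\le\Gamma\omega_\beta$ and $\omega_\beta\le\|J\|$, where $\Gamma$ does not depend on $\beta$. Thus \eqref{3.4} gives $R$ such that \eqref{3.6} holds outside $D_R$ for all $\beta$.

Let $w\in D_R$, and let $\CC\subset\QQ$ be compact. We split the expectation according to whether $\xi\in\CC+\mathbb B$. Lemma~\ref{L:2.4} gives
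$$
\E\big[\ww(X)\|r\|_3\,\chi(Y)\big]\le C_R\Big(\pP(\Omega\setminus\CC)^{1/2}+\sup_{D_R\times\T^2\times(\CC+\mathbb B)}\omega_\beta\Big).
$$
We choose $\CC$ so that the first term contributes at most $\e/2$.

The set under the supremum is compact, and $\CC+\mathbb B\subset\QQ$. At each of its points, $\MM$ is injective by Lemma~\ref{L:2.3}, so $\beta(\MM+\beta)^{-1}\to0$ strongly as $\beta\to0$. Since $J$ is compact, $\omega_\beta\to0$ pointwise. (Dense range and compactness are combined in a similar way in~\cite{KNS,LLL}.) The functions $\omega_\beta$ are continuous and monotone in $\beta$, so the convergence is uniform by Dini's theorem. This proves \eqref{3.6}, and hence \eqref{3.3}. \qed

\section{Proof of uniform irreducibility}\label{S:4}

We first steer the vorticity approximately and the particle exactly. The proof uses the method of Agrachev and Sarychev~\cite{AS}, in the scaling form of~\cite{GHM}.

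\begin{lemma}\label{L:4.1}
For any $w\in H^4$, $y,y'\in\T^2$, and any ball $O\subset H^4$, there is $\xi\in\Omega$ such that $Y=y'$ and $X$ belongs to the interior of $O$.
\end{lemma}

\begin{proof}
For $z,z'\in H^4\times\T^2$, write $z\leadsto z'$ if every neighbourhood of $z'$ can be reached from $z$ in arbitrarily short time. For a fixed control, the solution depends continuously on its initial condition. Hence this relation is transitive, and it is closed in $z'$. Solutions are smooth for $t>0$, so we may assume that the initial vorticity is smooth.

\smallskip
{\it Step 1: Moving the vorticity.} Let $E$ be the linear space of trigonometric polynomials $\phi$ such that $(w,y)\leadsto(w+s\phi,y)$ for all smooth $w$, all $y$, and all $s\in\R$. The controls $\xi_t=st\theta_l/\delta$ on $[0,\delta]$, with $\delta\to0$, show that $\phi_l\in E$ for $l\in\KK$.

Let $\phi\in E$, and consider the uncontrolled solution issued from $w+\delta^{-1/2}\phi$. The function $\zeta(s)=w_{\delta s}-\delta^{-1/2}\phi$ solves
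$$
\p_s\zeta=-B(\phi,\phi)+\delta^{1/2}\big(\nu\Delta\phi-\tilde B(\phi,\zeta)\big)+\delta\big(\nu\Delta\zeta-B(\zeta,\zeta)+Q\bar f\big).
$$
The energy estimate in $H^6$ shows that $\zeta$ is bounded on $[0,1]$, uniformly for small $\delta$. Hence $\zeta(1)\to w-B(\phi,\phi)$ in $H^4$, while the particle moves by $O(\delta^{1/2})$. Adding $\delta^{-1/2}\phi$ before this evolution and subtracting it afterwards, we obtain
$$
(w,y)\leadsto(w-B(\phi,\phi),y).
$$
We apply this to $s\e^{-1}\phi_l+\e\phi$ and let $\e\to0$. Since $B(\phi_l,\phi_l)=0$, it follows that $\tilde B(\phi_l,\phi)\in E$. By saturation and closedness, $(w,y)\leadsto(w',y)$ for every $w'\in H^4$.

\smallskip
{\it Step 2: Moving the particle.} With the control $\xi_t=-t\bar f$, the shear flow $u=\lambda e^{-\nu|l|^2t}e_l$ is an exact solution for $l\in\KK$. At least one of the fields $e_l$, $e_{-l}$ is non-zero at $y$. By choosing $\lambda$, we can therefore move the particle by any multiple of $l^\perp$ in any given time. Using two non-parallel vectors $l$ and Step~1, we see that $(w,y)\leadsto z'$ for every $z'$.

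The time can also be prescribed. Indeed, $(0,y)$ is an equilibrium for the control $-t\bar f$. We first choose a short control that leads from a neighbourhood of $(0,y)$ to the target neighbourhood. We then approach $(0,y)$ so closely that we can wait in that neighbourhood for any time up to $\tau$.

\smallskip
{\it Step 3: Exact position.} Let $w_*$ be the centre of $O$. Choose $s\in(0,\tau)$ so small that the uncontrolled solution issued from $w_*$ lies in the interior of $O$ at time $s$. Let $y_*$ be the point that this solution carries to $y'$. We apply Lemma~\ref{L:2.2}, with $s$ in place of $\tau$, and the implicit function theorem. They show that every state close to $(w_*,y_*)$ can be steered in time $s$ to a state with position $y'$ and vorticity in the interior of $O$. By Step~2, such a state can be reached from $(w,y)$ at time $\tau-s$.
\end{proof}

Now fix $(w,y,y')$ and $O$, and let $\xi^0$ be given by Lemma~\ref{L:4.1}. By Lemma~\ref{L:2.2}, there are indices $i_1,i_2$ such that $\p_{i_1}Y$ and $\p_{i_2}Y$ are linearly independent at $\xi^0$. Write
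$$
\xi=\xi^\perp+s_1h_{i_1}+s_2h_{i_2},
$$
where $s=(s_1,s_2)$ is a non-degenerate Gaussian vector independent of $\xi^\perp$. Both $s$ and $\xi^\perp$ are continuous functions of $\xi$, because the $\dot h_i$ are step functions.

We apply the inverse function theorem with parameters. It gives a ball $V$ around $y'$ with the following property, valid for all $\xi^\perp$ close to $(\xi^0)^\perp$ and all initial conditions close to $(w,y)$ in $H^3\times\T^2$. The map $s\mapsto Y$ sends a bounded set, on which $X\in O$, diffeomorphically onto $V$, with bounded Jacobian. The Wiener measure has full support. Hence, for these initial conditions,
$$
\E\big[\mathbf 1_O(X)\chi(Y)\big]\ge c>0
$$
for every test density $\chi$ supported in $V$.

The ball $O$ is closed in $H^3$, and the kernels are weakly continuous in their second index. Letting $\chi$ tend to a Dirac mass, we conclude that $L_{y,y'}(w,O)$ is bounded below in a neighbourhood of the chosen point $(w,y,y')$. The compactness of $D_R\times\T^2\times\T^2$ gives uniform irreducibility. This completes the proofs of Theorems~\ref{T:1.2} and~\ref{T:1.1}. \qed

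\end{document}
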